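\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\gw}{\operatorname{gw}}
\newcommand{\sign}{\operatorname{sign}}

\title{Retrieval in the Hopfield Model up to the\\ Amit--Gutfreund--Sompolinsky Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the storage capacity of the Hopfield model, in which $\alpha n$ random binary patterns are stored in a network of $n$ neurons. In 1985, Amit, Gutfreund and Sompolinsky used the replica method to predict that, for all $\alpha<\alpha_*=0.1379\ldots$, each pattern lies close to a local minimum of the energy that is protected by a barrier of order $n$. Rigorous arguments have stopped short of this value. We prove the prediction for every $\alpha<\alpha_*$, with an overlap at least as large as the predicted one. In the other direction, we show that for $\alpha\ge0.18$ there is no such barrier within distance $0.02n$ of a pattern. The proof, like a strategy recently introduced for phase synchronization, combines a Lipschitz surrogate with a leave-one-out analysis. It shows that the error of the replica symmetric formula is monotone in the overlap, so that two ground state energies can be compared without computing either.
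\end{abstract}

\section{Introduction}

This paper concerns the Hopfield model of associative memory \cite{hopfield}. Let $\xi^1,\ldots,\xi^p$ be independent patterns, each uniform on $\{\pm1\}^n$, and assume throughout that $p/n\to\alpha\in(0,\infty)$. The number $\alpha$ is called the load. A configuration $\sigma\in\{\pm1\}^n$ has energy
\begin{align}
H(\sigma)=-\frac1{2n}\sum_{\mu=1}^p\ip{\xi^\mu}{\sigma}^2 .
\end{align}
The network updates one neuron at a time by the rule $\sigma_i\leftarrow\sign\big(\sum_{j\ne i}\sum_\mu\xi_i^\mu\xi_j^\mu\sigma_j\big)$, keeping $\sigma_i$ in case of a tie. Its fixed points are the local minima of $H$ under single flips.

At a positive load the patterns themselves are not fixed points. One asks instead for a nearby local minimum surrounded by an energy barrier. For $m\in[0,1]$, let $[m]$ be the smallest element of $\{-1,-1+2/n,\ldots,1\}$ that is at least $m$. Define the energy profile around the $\mu$th pattern by
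\begin{align}\label{eq:profile}
E_n^\mu(m)=\frac1n\min\big\{H(\sigma):\ip{\xi^\mu}{\sigma}=n[m]\big\}.
\end{align}
The minimum runs over the Hamming sphere of radius $n(1-[m])/2$, and $m$ is called the overlap. We say that the load $\alpha$ permits \emph{$\delta$-retrieval} if there are $1-2\delta\le m<m'\le1$ and $\epsilon>0$ such that, with probability tending to one,
\begin{align}\label{eq:retrieval}
E_n^\mu(m)\ge E_n^\mu(m')+\epsilon,\qquad\forall\mu\in[p].
\end{align}
In that case each pattern has a fixed point within distance $\delta n$, and every path of single flips from that point to the sphere of overlap $m$ climbs by at least $\epsilon n$.

Amit, Gutfreund and Sompolinsky \cite{ags85,ags87} analyzed the model with the replica method. To state their prediction, let $\Phi$ and $\varphi$ be the standard normal distribution function and density, and put
\begin{align}
a(m)=\Phi^{-1}\Big(\frac{1+m}2\Big),\qquad \chi(m)=2\varphi(a(m)),\qquad \psi(m)=\frac{m}{a(m)}-\chi(m),
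\end{align}
with $\chi(1)=0$. Their replica symmetric calculation at zero temperature amounts to replacing (\ref{eq:profile}) by
\begin{align}\label{eq:rs}
e_\alpha(m)=-\frac12\Big(m^2+\big(\sqrt\alpha+\chi(m)\big)^2\Big).
\end{align}
The critical points of $e_\alpha$ in $(0,1)$ solve $\psi(m)=\sqrt\alpha$. The function $\psi$ has a single maximum, at $m_*=0.967\ldots$, and the predicted capacity is
\begin{align*}
\alpha_*=\psi(m_*)^2=0.1379\ldots.
\end{align*}
For $\alpha<\alpha_*$, the predicted overlap of the retrieval state is the solution $m_\alpha\in(m_*,1)$ of $\psi(m)=\sqrt\alpha$.

Newman \cite{newman} proved that retrieval is possible for $\alpha\le0.056$. This was improved to $0.071$ by Loukianova \cite{louk94} and to $0.08$ by Talagrand \cite{tal98}. Feng, Shcherbina and Tirozzi \cite{fst} obtained a fixed point near each pattern for $\alpha\le0.113$. A Gaussian comparison used by Stojnic \cite{stojnic} gives $0.1294$ in the Gaussian version of the problem. To our knowledge, no proof has reached $\alpha_*$. This leaves the following questions.

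\medskip
{\centering\emph{Question 1: Does the Hopfield model retrieve its patterns at every load below $\alpha_*$?}\par}
\medskip
{\centering\emph{Question 2: How far above $\alpha_*$ can accurate retrieval persist?}\par}
\medskip

Our answers are collected in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:main}
In each statement below, the conclusion holds simultaneously for all $\mu\in[p]$ with probability at least $1-e^{-cn}$ for all large $n$, where $c>0$ does not depend on $n$.
\begin{enumerate}
\item Suppose $\alpha<\alpha_*$. There is $m_0\in(m_*,m_\alpha)$ such that for every $m\in(m_0,m_\alpha)$ we have $e_\alpha(m)>e_\alpha(m_\alpha)$, and for every $\epsilon<e_\alpha(m)-e_\alpha(m_\alpha)$,
\begin{align*}
E_n^\mu(m)\ge E_n^\mu(m_\alpha)+\epsilon .
\end{align*}
\item Suppose $\alpha\ge0.18$ and $0.96\le m<m'\le1$. Then
\begin{align*}
E_n^\mu(m)\le E_n^\mu(m')-\frac{m'-m}{200}.
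\end{align*}
\end{enumerate}
\end{theorem}

The first part settles Question 1. Every $\alpha<\alpha_*$ permits $\delta$-retrieval for every $\delta>(1-m_\alpha)/2$, and in particular for $\delta=0.0164$. Thus the network is at least as accurate as predicted, and on the stated range of $m$ its barrier is at least as high as predicted.

The second part answers Question 2 only in part. It shows that the supremum of the loads permitting $0.02$-retrieval lies in $[\alpha_*,0.18]$, but we do not determine this supremum. It is not expected to equal $\alpha_*$: calculations with replica symmetry breaking put the capacity near $0.13819$ \cite{sk94}. If they are correct, our lower bound is within $3\times10^{-4}$ of the truth.

The obstacle to reaching $\alpha_*$ is as follows. Newman's method takes $m'=1$ in (\ref{eq:retrieval}). The energy of the pattern itself is explicit, so a one-sided estimate of $E_n^\mu(m)$ is enough. However, this choice is predicted to fail beyond $\alpha\approx0.1298$ \cite{stojnic}. At larger loads both sides of (\ref{eq:retrieval}) are spin glass ground state energies, and (\ref{eq:rs}) is believed to be wrong for both. The barrier vanishes as $\alpha\uparrow\alpha_*$ in the replica symmetric picture, so separate estimates of the two sides would have to be extremely precise. We show instead that the \emph{error} of (\ref{eq:rs}) is non-increasing in $m$, which is the direction that favors retrieval.

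Our argument has parallels with the analysis of phase synchronization by Zhang \cite{zhang}. There, the goal is to count the badly behaved coordinates of a fixed point of an entrywise normalization map. Zhang freezes the overlap with the signal as an external parameter, replaces the normalization by a Lipschitz surrogate, and leaves out one coordinate to turn the count into a Gaussian tail probability. Our count of wrong neurons has analogous steps. The surrogate of \cite{zhang} must be a contraction, which costs constant factors that we cannot afford. We impose the Lipschitz property on an optimal value instead of an iteration. This produces a surrogate local field that is an odd and $1$-Lipschitz function of the left-out data, and the Gaussian isoperimetric inequality bounds its tail with no loss in the constant.

\medskip\noindent
\emph{Related Literature.} If no errors are allowed, the number of patterns that can be stored is of order $n/\log n$ \cite{mprv}. Convergence of the dynamics at a small positive load was proved in \cite{kp}, and lower bounds on the retrieval error appear in \cite{louk97}. The equilibrium theory at positive temperature is developed in \cite{bg,tal98,talbook}. The effect of replica symmetry breaking on the capacity was first estimated in \cite{cag} and later revised in \cite{sk94}.

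The closest work is that of Stojnic \cite{stojnic}, who formulates the capacity through the profile (\ref{eq:profile}) and evaluates it by his lifted random duality framework. The first level of that framework gives $e_\alpha$ as a lower bound on the profile. This suffices when $m'=1$. The value $\alpha_*$ is obtained there by treating the bound as the profile itself, and the next level gives $0.138186$. A lower bound on a function does not by itself give a lower bound on its increments, which is what (\ref{eq:retrieval}) requires.

Recent work on mean-field spin glasses uses barriers around strictly stable states to prove slow mixing \cite{sellke,mw}, and uses high magnetization to obtain efficient samplers \cite{bar,kstz}. These papers do not address the capacity. Among our tools, leave-one-out arguments go back to the cavity method \cite{mpv,talbook} and, in synchronization, to \cite{zb}. Testing a limiting energy against a smooth function at a contact point is an idea from Mourrat's work on non-convex spin glasses \cite{mourrat}. Our passage between binary and Gaussian patterns uses Lindeberg's method in the form of \cite{chatterjee}.

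\medskip\noindent
\emph{Organization.} Section \ref{sec:det} contains the deterministic reductions. Section \ref{sec:analysis} analyzes the constrained ground state in two steps. Section \ref{sec:disc} discusses what remains open. The main results are proved in Section \ref{sec:proofs}, and the lemmas in the supplementary material.

\medskip\noindent
\emph{Notations.} We write $[p]=\{1,\ldots,p\}$ for an integer $p\ge2$, and $\one$ for the all-ones vector. The symbol $\norm\cdot$ denotes the Euclidean norm of a vector and the operator norm of a matrix. For $\sigma\in\{\pm1\}^n$, let $\bar\sigma=n^{-1}\sum_i\sigma_i$ and $\sigma_\perp=\sigma-\bar\sigma\one$. Let $\Sigma_m=\{\sigma:\bar\sigma=[m]\}$ and $q=p-1$. The matrices $R$ and $G$ are $q\times n$, with independent uniform signs and independent standard normal entries respectively. The letter $g$ denotes a standard normal vector, and $\gw(S)=\E\sup_{y\in S}\ip gy$ is the Gaussian width of $S$. Constants $C,c>0$ may change from line to line and do not depend on $n$.

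\section{A Deterministic Analysis Through the Energy Profile}\label{sec:det}

We first express the profile through a norm maximization. We then show how the monotonicity of a function can be tested at a single point.

\subsection{Separating the Retrieved Pattern from the Others}

Fix $\mu$, and multiply the $i$th coordinate of every pattern and every configuration by $\xi_i^\mu$. The $\mu$th pattern becomes $\one$, and the others form a matrix distributed as $R$. For a $q\times n$ matrix $A$, define $M_m(A)=\max_{\sigma\in\Sigma_m}\norm{A\sigma}$. Then
\begin{align}\label{eq:gauge}
E_n^\mu(m)=-\frac12\Big([m]^2+n^{-2}M_m(R)^2\Big).
\end{align}
Comparing with (\ref{eq:rs}), the replica symmetric prediction is that $M_m(R)/n\approx\sqrt\alpha+\chi(m)$. We need a few facts about these functions.

\begin{lemma}\label{lem:rs}
On $(0,1)$ we have $\chi'=-a$ and $e_\alpha'=a(\sqrt\alpha-\psi)$. There is $m_*$ with $a(m_*)>2$ such that $\psi$ is strictly increasing on $(0,m_*]$ and strictly decreasing to $0$ on $[m_*,1)$. For $m\ge m_*$ we have $\chi(m)\le\psi(m)/4$.
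\end{lemma}

\subsection{Freezing the Overlap}

A hard constraint on $\bar\sigma$ interacts badly with leaving out a neuron. We will replace it by a smooth potential that pins the overlap near one value. Near that value, the potential acts on each neuron as a constant external field. The next lemma supplies such potentials and requires no concavity.

\begin{lemma}\label{lem:test}
Let $h$ be continuous on an open interval $J$. If $h$ is not non-decreasing, there are a compact interval $I\subset J$ and $\theta\in C^1(I)$ with $\theta'>0$ such that $h+\theta$ has a unique maximizer on $I$, and this maximizer is interior. If $h$ is not non-increasing, the same holds with $\theta'<0$.
\end{lemma}

\subsection{Implications for the Dynamics}

The following standard consequence explains the definition (\ref{eq:retrieval}).

\begin{lemma}\label{lem:dyn}
Suppose $E_n^\mu(m)\ge E_n^\mu(m')+\epsilon$ with $m<m'$ and $\epsilon>0$. Let $\sigma^\mu$ minimize $H$ on the ball $\{\sigma:\ip{\xi^\mu}\sigma\ge n[m]\}$. Then $\sigma^\mu$ is a fixed point of the network. If $\beta\ge2/\epsilon$, Glauber dynamics at inverse temperature $\beta$ started from $\sigma^\mu$ stays in the ball for $e^n$ steps with probability at least $1-(2/e)^n$.
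\end{lemma}

\section{Analysis on the Constrained Ground State}\label{sec:analysis}

By (\ref{eq:gauge}), it remains to understand how $M_m(R)$ changes with $m$. Define its Gaussian counterpart
\begin{align*}
L_n(m)=n^{-1}\,\E M_m(G),\qquad m\in[0,1].
\end{align*}
We do not need $L_n$ to converge. The following compactness statement is enough.

\begin{lemma}\label{lem:limit}
Every subsequence has a further subsequence along which $L_n$ converges uniformly on $[0,1]$ to a continuous function $L$ with $L(1)=\sqrt\alpha$. Along it, $\sup_m|n^{-1}M_m(G)-L(m)|\to0$ in probability.
\end{lemma}

We call any such $L$ a \emph{limit profile}. Limits in statements about $L$ are taken along its subsequence.

\subsection{High-level Idea of Our Analysis}

\emph{Step 1: Clip the contribution of each pattern.} We have $\norm{A\sigma}=\max_{\norm u\le1}u^\top A\sigma$. If the coordinates of $u$ are capped, no single pattern has much influence, and $R$ can be exchanged for $G$. We must then show that the few coordinates above the cap bring no gain. This is a real issue, since a configuration could try to align with a second pattern.

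\medskip\noindent
\emph{Step 2: Leave out one neuron.} Suppose that $\sigma$ maximizes $\norm{G\sigma}$ in an external field $\lambda$. Let $x$ be the last column of $G$, and let $Y(y)$ be the optimal value of the other neurons when the last one contributes the vector $y$. The last neuron compares $Y(x)+\lambda$ with $Y(-x)-\lambda$, so
\begin{align*}
\sigma_n=\sign\big(\lambda+Z(x)\big),\qquad Z(x)=\frac{Y(x)-Y(-x)}2 .
\end{align*}
The maximizer may jump as $x$ varies. The surrogate field $Z$, however, is $1$-Lipschitz, and it is odd, so its median is zero. Hence the fraction of wrong neurons is at most $\Phi(-\lambda)$. This fraction equals $\Phi(-a(m))$ at overlap $m$, so $\lambda\le a(m)$. The field needed to hold the overlap at $m$ is $-L'(m)$, and we arrive at $L'\ge-a=\chi'$.

\subsection{Step 1: A Clipped Surrogate and the Passage to Gaussian Patterns}

Set $\tau=n^{-2/5}$ and $U=\{u\in\R^q:\norm u\le1,\ \norm u_\infty\le\tau\}$. Our surrogate for $\norm y$ is $\max_{u\in U}\ip uy$. When the constraint $\norm u\le1$ is active, its maximizer has coordinates $\tau g_t(y_\nu)$ for some $t>0$, where $g_t(x)=x/\max\{|x|,t\}$ is the truncated normalization of \cite{zhang}. Let $\mathcal N$ be the set of points of the grid $n^{-2}\mathbb Z^q$ in the unit ball.

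\begin{lemma}\label{lem:lindeberg}
Let $S\subset[q]$, and let $\mathcal T\subset\mathcal N\times\{\pm1\}^n$ be a non-empty set such that $|u_\nu|\le\tau$ whenever $(u,\sigma)\in\mathcal T$ and $\nu\notin S$. Let $A$ have the rows of $R$ on $S$ and the rows of an independent $G$ outside $S$. Then
\begin{align*}
\Big|\E\max_{\mathcal T}u^\top R\sigma-\E\max_{\mathcal T}u^\top A\sigma\Big|\le Cn^{19/20}\log n .
\end{align*}
\end{lemma}

The coordinates above the cap act on the neurons as a random field. This field does not help when the overlap is high enough. Call $m\in(0,1]$ \emph{admissible} if
\begin{align}\label{eq:adm}
\sqrt{1-m^2}+\frac{\chi(m)}{\sqrt\alpha}<\frac{2m}\pi .
\end{align}
If $m$ is admissible, then so is every larger overlap.

\begin{lemma}\label{lem:sparse}
Let $m$ be admissible and let $g$ be independent of $G$. For all large $n$ and all $r,s\ge0$ with $r^2+s^2=1$,
\begin{align*}
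\E\max_{\sigma\in\Sigma_m}\Big(\sqrt{\pi/2}\;s\ip g\sigma+r\norm{G\sigma}\Big)\le nL_n(m).
\end{align*}
\end{lemma}

The two lemmas give the conclusion of this step.

\begin{proposition}\label{prop:univ}
Let $m$ be admissible and $\epsilon>0$. There is $c>0$ such that, for all large $n$,
\begin{align*}
\p\big(|n^{-1}M_m(R)-L_n(m)|>\epsilon\big)\le e^{-cn}.
\end{align*}
\end{proposition}

\subsection{Step 2: Leave-One-Out Analysis with a Lipschitz Field}

The Lipschitz property of $Z$ bounds its tail from above. For the second part of Theorem \ref{thm:main} we also need a bound from below, which comes from a direction along which $Z$ increases steadily. Define
\begin{align}\label{eq:kappa}
\gamma(m)=\frac{\chi(m)}{\sqrt\alpha+m\chi(m)},\qquad\kappa(m)=1-(1-m)\Big(1+\sqrt{\gamma(m)}\Big)^2 .
\end{align}

\begin{lemma}\label{lem:cap}
Let $L$ be a limit profile and $m\in(0,1)$. Then $L(m)\ge\sqrt\alpha+m\chi(m)$. Moreover, suppose a random configuration $\sigma$ satisfies $\bar\sigma\to m$ and $\norm{G\sigma}/n\to L(m)$ in probability. Then for every $\kappa'<\kappa(m)$,
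\begin{align*}
\p\Big(\ip{G\sigma}{G\one}>\kappa'\norm{G\sigma}\norm{G\one}\Big)\to1 .
\end{align*}
\end{lemma}

The next proposition is the core of the paper. Its first inequality does not use Lemma \ref{lem:cap}.

\begin{proposition}\label{prop:loo}
Let $L$ be a limit profile, $I\subset(0,1)$ a compact interval, and $V\in C^1(I)$. Suppose $L+V$ has a unique maximizer $m$ on $I$, and that $m$ is interior. Then
\begin{align*}
V'(m)\le a(m).
\end{align*}
If $\kappa(m)>0$, then also $V'(m)\ge\kappa(m)a(m)$.
\end{proposition}

With Lemma \ref{lem:test}, these pointwise bounds become monotonicity statements.

\begin{corollary}\label{cor:mono}
Let $L$ be a limit profile. Then $L-\chi$ is non-decreasing on $[0,1]$. On any open interval $J\subset(0,1)$ where $\kappa>0$, the function $L$ is locally Lipschitz and $L'\le-\kappa a$ almost everywhere.
\end{corollary}

\subsection{Energy Barriers}

Combining the two steps yields a comparison between the true profile and the replica symmetric one, valid at every load.

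\begin{theorem}\label{thm:compare}
Let $m$ be admissible, $m<m'\le1$, and $\epsilon>0$. There is $c>0$ such that for all large $n$, with probability at least $1-e^{-cn}$, the following hold for all $\mu\in[p]$.
\begin{enumerate}
\item $E_n^\mu(m)-E_n^\mu(m')\ge e_\alpha(m)-e_\alpha(m')-\epsilon$.
\item If $\kappa>0$ on $(m,m')$, then
\begin{align*}
E_n^\mu(m')-E_n^\mu(m)\ge\int_m^{m'}\Big(\kappa(z)a(z)\big(\sqrt\alpha+z\chi(z)\big)-z\Big)dz-\epsilon .
\end{align*}
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows once the hypotheses are checked at the relevant overlaps.

\section{Discussions}\label{sec:disc}

\subsection{The Exact Capacity}
We have not shown that the capacity is strictly larger than $\alpha_*$. By Corollary \ref{cor:mono}, on the Gaussian side this comes down to the strict inequality $L(m_*)<\sqrt\alpha+\chi(m_*)$, that is, to the failure of replica symmetry at one point. The gap between $\alpha_*$ and $0.18$ comes mostly from Lemma \ref{lem:cap}, which uses the crude reference direction $G\one$. A direction closer to the ground state should narrow it. Our upper bound also says nothing about barriers at overlaps below $0.96$.

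\subsection{Basins of Attraction}
Theorem \ref{thm:main} locates a deep valley near each pattern. It does not say which initial configurations flow into that valley. At loads close to $\alpha_*$, the energy of the pattern itself is expected to lie above the barrier, so energy considerations alone cannot decide this.

\subsection{Positive Temperature}
Lemma \ref{lem:dyn} gives metastability at sufficiently low temperature for each $\alpha<\alpha_*$. The analysis in \cite{ags87} predicts a full retrieval region in the plane of load and temperature. At positive temperature the gradient of the surrogate field is a thermal average, and reaching the predicted boundary would require a sharp bound on its norm.

\section{Proofs}\label{sec:proofs}

We use the following standard results; see \cite{blm,lt}.
\begin{itemize}
\item[(F1)] \emph{Gaussian isoperimetry} \cite{borell,st}. If $F$ is $1$-Lipschitz and $F(g)$ has median $0$, then $\p(F(g)\le-s)\le\Phi(-s)$ for $s>0$. If $F$ is $\ell$-Lipschitz, then $\p(|F(g)-\E F(g)|\ge s)\le2e^{-s^2/(2\ell^2)}$.
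\item[(F2)] \emph{Talagrand's inequality.} If $F$ is convex and $\ell$-Lipschitz in the Frobenius norm, then $\p(|F(R)-\E F(R)|\ge s)\le Ce^{-s^2/(C\ell^2)}$ for a universal $C$.
\item[(F3)] \emph{Sudakov--Fernique.} If centered Gaussian processes satisfy $\E(X_s-X_t)^2\le\E(X'_s-X'_t)^2$ for all $s,t$, then $\E\sup X\le\E\sup X'$.
\item[(F4)] \emph{Chevet--Gordon} \cite{gordon}. If $T\subset\R^q$ lies on the unit sphere and $S\subset\R^n$ lies on the sphere of radius $\rho$, then $\E\sup_{u\in T,y\in S}u^\top Gy\le\rho\gw(T)+\gw(S)$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:univ}]
The function $M_m$ is convex and $\sqrt n$-Lipschitz. By (F2), it suffices to show that $\E M_m(R)=nL_n(m)+o(n)$.

Rounding the coordinates of a vector $u$ in the unit ball toward zero gives a point of $\mathcal N$, and preserves membership in $U$. It changes $u^\top A\sigma$ by at most $n^{-2}\sqrt{qn}\norm A$, whose expectation is $O(1)$ for $A=R$ and $A=G$. We may therefore restrict $u$ to $\mathcal N$.

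\emph{Lower bound.} Let $\hat\sigma$ be the first maximizer of $\norm{G\sigma}$ in a fixed ordering of $\Sigma_m$, and let $\hat u=G\hat\sigma/\norm{G\hat\sigma}$. Replacing $G$ by $OG$, with $O$ orthogonal, leaves $\hat\sigma$ unchanged and replaces $\hat u$ by $O\hat u$. Hence $\hat u$ is uniform on the sphere, and $\p(\hat u\in U)\to1$. Since $0\in U$ and $\E M_m(G)^2=O(n^2)$, we get
\begin{align*}
\E\max_{u\in U\cap\mathcal N,\,\sigma\in\Sigma_m}u^\top G\sigma\ge nL_n(m)-o(n).
\end{align*}
Lemma \ref{lem:lindeberg} with $S=\emptyset$ then gives $\E M_m(R)\ge nL_n(m)-o(n)$.

\emph{Upper bound.} Write each $u\in\mathcal N$ as $v+w$, where $v$ keeps the coordinates of absolute value larger than $\tau$. There are at most $n^{4/5}$ of them, so $v$ takes at most $\exp(Cn^{4/5}\log n)$ values. Fix one value $v$, let $S$ be its support, and put $s=\norm v$ and $r=\sqrt{1-s^2}$. Define
\begin{align*}
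Q_v(A)=\max\big\{(v+w)^\top A\sigma:\ \sigma\in\Sigma_m,\ w\in U,\ w_S=0,\ v+w\in\mathcal N\big\}.
\end{align*}
By Lemma \ref{lem:lindeberg}, we may replace the rows of $R$ outside $S$ by Gaussian rows at a cost of $o(n)$, uniformly in $v$. For the rows in $S$, note that $\sqrt{\pi/2}\,\E[G_{\nu i}\mid\sign G_{\nu i}]=\sign G_{\nu i}$. Since $Q_v$ is convex and $\norm w\le r$, Jensen's inequality gives
\begin{align*}
\E Q_v(R)\le\E\max_{\sigma\in\Sigma_m}\Big(\sqrt{\pi/2}\;v^\top G\sigma+r\norm{G_{S^c}\sigma}\Big)+o(n),
\end{align*}
where $G_{S^c}$ consists of the rows outside $S$. The vector $G^\top v$ has the law of $sg$ and is independent of $G_{S^c}$. Appending $|S|$ new independent rows to $G_{S^c}$ only increases the norm. Lemma \ref{lem:sparse} therefore gives $\E Q_v(R)\le nL_n(m)+o(n)$, uniformly in $v$.

Each $Q_v$ is convex and $\sqrt n$-Lipschitz. By (F2) and a union bound,
\begin{align*}
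\E\max_vQ_v(R)\le\max_v\E Q_v(R)+C\sqrt{n\cdot n^{4/5}\log n}\le nL_n(m)+o(n).
\end{align*}
The left side is at least $\E M_m(R)-O(1)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loo}]
Put $\lambda=V'(m)$. Let $\hat\sigma$ maximize
\begin{align*}
\mathcal H(\sigma)=\norm{G\sigma}+nV(\bar\sigma)\qquad\text{over }\{\sigma:\bar\sigma\in I\},
\end{align*}
with ties broken uniformly at random, and let $\hat u=G\hat\sigma/\norm{G\hat\sigma}$. By Lemma \ref{lem:limit} and the uniqueness of $m$, the overlap of $\hat\sigma$ converges to $m$ and $\norm{G\hat\sigma}/n\to L(m)$, both in probability. The coordinates of $\hat\sigma$ are exchangeable, so
\begin{align}\label{eq:fraction}
\p(\hat\sigma_n=-1)\to\frac{1-m}2=\Phi(-a(m)).
\end{align}

\emph{The surrogate field.} Write $G=(G',x)$, where $x$ is the last column. Write $\sigma=(\sigma',\sigma_n)$, and set $z(\sigma')=n^{-1}\sum_{i<n}\sigma_i$. Fix $\delta>0$ with $[m-2\delta,m+2\delta]\subset I$, and let
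\begin{align*}
\omega=\max_{|z-m|\le2\delta}|V'(z)-\lambda| .
\end{align*}
Note that $\omega\to0$ as $\delta\to0$. Let $\mathcal K$ be a non-empty closed subset of the unit sphere of $\R^q$ that depends only on $G'$ and satisfies $\p(\hat u\in\mathcal K)\to1$. For $y\in\R^q$, define
\begin{align*}
Y(y)=\max_{u\in\mathcal K,\ |z(\sigma')-m|\le\delta}\Big(\ip u{G'\sigma'+y}+nV(z(\sigma'))\Big),\qquad Z(y)=\frac{Y(y)-Y(-y)}2 .
\end{align*}
These functions depend only on $G'$, which is independent of $x$. The function $Y$ is a maximum of $1$-Lipschitz functions. Thus $Z$ is $1$-Lipschitz, and it is odd.

Suppose $n>1/\delta$, $|z(\sigma')-m|\le\delta$, and $s\in\{\pm1\}$. Then $(\sigma',s)$ has overlap in $I$, and the mean value theorem gives
\begin{align*}
\Big|\mathcal H(\sigma',s)-\norm{G'\sigma'+sx}-nV(z(\sigma'))-s\lambda\Big|\le\omega .
\end{align*}
It follows that $\mathcal H(\hat\sigma)\ge Y(sx)+s\lambda-\omega$ for both values of $s$. Let $\mathcal E$ be the event that $\hat u\in\mathcal K$ and $|z(\hat\sigma')-m|\le\delta$, so that $\p(\mathcal E)\to1$. On $\mathcal E$ we also have $\mathcal H(\hat\sigma)\le Y(\hat\sigma_nx)+\hat\sigma_n\lambda+\omega$. Comparing this with the lower bound for $s=-\hat\sigma_n$, we obtain
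\begin{align}\label{eq:sign}
\hat\sigma_n\big(\lambda+Z(x)\big)\ge-\omega\qquad\text{on }\mathcal E.
\end{align}

\emph{The upper bound on $\lambda$.} Take $\mathcal K$ to be the whole sphere. Suppose $\lambda>a(m)$, and choose $\delta$ so that $\lambda-\omega>a(m)$. Given $G'$, the variable $Z(x)$ is symmetric and so has median zero. By (\ref{eq:sign}) and (F1),
\begin{align*}
\p(\hat\sigma_n=-1)\le\p\big(Z(x)\le-\lambda+\omega\big)+o(1)\le\Phi(-\lambda+\omega)+o(1).
\end{align*}
This contradicts (\ref{eq:fraction}).

\emph{The lower bound on $\lambda$.} Fix $\kappa'\in(0,\kappa(m))$. Let $u'=G'\one/\norm{G'\one}$ and $\mathcal K=\{u:\norm u=1,\ \ip u{u'}\ge\kappa'\}$. We have $\norm{u'-G\one/\norm{G\one}}\le2\norm x/\norm{G\one}\to0$ in probability. Lemma \ref{lem:cap}, applied with a number between $\kappa'$ and $\kappa(m)$, shows that $\p(\hat u\in\mathcal K)\to1$.

For every $y$ and every $t\ge0$, the definition of $\mathcal K$ gives $Y(y+tu')\ge Y(y)+\kappa't$. Using this at $y$ and at $-y-tu'$ yields $Z(y+tu')\ge Z(y)+\kappa't$. Hence, for $b\ge0$, each line parallel to $u'$ meets $\{|Z|\le b\}$ in an interval of length at most $2b/\kappa'$. Among intervals of a given length, the centered one has the largest Gaussian measure. Therefore $\p(|Z(x)|\le b)\le2\Phi(b/\kappa')-1$, and by symmetry
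\begin{align*}
\p\big(Z(x)<-b\big)\ge\Phi(-b/\kappa').
\end{align*}
Take $b=\max\{\lambda+\omega,0\}$. By (\ref{eq:sign}), the events $\mathcal E$ and $\{Z(x)<-b\}$ together force $\hat\sigma_n=-1$. So (\ref{eq:fraction}) gives $b\ge\kappa'a(m)>0$, that is, $\lambda+\omega\ge\kappa'a(m)$. Let $\delta\to0$ and $\kappa'\uparrow\kappa(m)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
Suppose $L-\chi$ is not non-decreasing on $(0,1)$. Take $I$ and $\theta$ from Lemma \ref{lem:test}, and set $V=\theta-\chi$. Then $V'=\theta'+a>a$ on $I$, which contradicts Proposition \ref{prop:loo}. Continuity extends the monotonicity to $[0,1]$.

Next let $F$ be a primitive of $\kappa a$ on $J$. If $L+F$ is not non-increasing on $J$, Lemma \ref{lem:test} gives $V=F+\theta$ with $V'<\kappa a$, again a contradiction. The increments of $L$ thus lie between those of the $C^1$ functions $\chi$ and $-F$, which proves the second claim.
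\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Let $L$ be a limit profile, and put $E(z)=-(z^2+L(z)^2)/2$. We first prove both inequalities for $E$, with $\epsilon=0$.

Let $\Lambda=\sqrt\alpha+\chi$ and $D=\Lambda-L$. The function $\Lambda$ is non-increasing. By Corollary \ref{cor:mono}, so is $D$. Since $D(1)=0$ and $L\ge0$, we have $0\le D\le\Lambda$. Now
\begin{align*}
E-e_\alpha=\frac{\Lambda^2-L^2}2=\frac{D(2\Lambda-D)}2 ,
\end{align*}
and the last expression is non-decreasing in each of $D$ and $\Lambda$ on the region $0\le D\le\Lambda$. Hence $E-e_\alpha$ is non-increasing, which is the first inequality.

If $\kappa>0$ on $(m,m')$, then $E$ is locally Lipschitz there and continuous at the endpoints. By Corollary \ref{cor:mono} and Lemma \ref{lem:cap}, for almost every $z\in(m,m')$,
\begin{align*}
E'(z)=-z-L(z)L'(z)\ge\kappa(z)a(z)\big(\sqrt\alpha+z\chi(z)\big)-z .
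\end{align*}
Integration gives the second inequality.

The bounds do not depend on the limit profile. By Lemma \ref{lem:limit}, they therefore hold for $-(z^2+L_n(z)^2)/2$ up to an error $o(1)$ along the full sequence. Both $m$ and $m'$ are admissible. We conclude by (\ref{eq:gauge}), Proposition \ref{prop:univ}, and a union bound over the $p$ patterns.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part 1.} By Lemma \ref{lem:rs}, we have $m_\alpha>2\Phi(2)-1>0.954$ and $\chi(m_\alpha)\le\psi(m_\alpha)/4=\sqrt\alpha/4$. At $m=m_\alpha$, the left side of (\ref{eq:adm}) is thus below $0.3+0.25$, and the right side exceeds $0.6$. By continuity, there is $m_0\in(m_*,m_\alpha)$ such that every $m\ge m_0$ is admissible. On $(m_*,m_\alpha)$ we have $\psi>\sqrt\alpha$, so $e_\alpha$ is strictly decreasing there. Apply the first part of Theorem \ref{thm:compare} with $m'=m_\alpha$.

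\emph{Part 2.} Here $\sqrt\alpha>0.424$. At the overlap $0.96$ we have $a=2.0537\ldots$ and $\chi=0.0968\ldots$. The left side of (\ref{eq:adm}) is then below $0.28+0.23$ and the right side exceeds $0.61$, so every $m\ge0.96$ is admissible.

The function $\gamma(z)=(z+\sqrt\alpha/\chi(z))^{-1}$ is decreasing, and $\gamma(0.96)<0.19$. By (\ref{eq:kappa}), we get $\kappa\ge0.917$ on $[0.96,1)$. The integrand in Theorem \ref{thm:compare} equals $z(\kappa(z)B(z)-1)$, where $B(z)=\sqrt\alpha\,a/z+a\chi$. Regard $B$ as a function of $a$. Since $dz/da=\chi$ and $d\chi/da=-a\chi$,
\begin{align*}
\frac{dB}{da}=\frac{\sqrt\alpha}z\Big(1-\frac{a\chi}z\Big)-(a^2-1)\chi .
\end{align*}
Both $a\chi/z$ and $(a^2-1)\chi$ decrease for $a>\sqrt3$. At $z=0.96$ they are below $0.21$ and $0.32$ respectively. So $dB/da>0.424\times0.79-0.32>0$ on $[0.96,1)$, and there $B\ge B(0.96)>1.105$. Thus $\kappa B>1.01$, and the integrand exceeds $0.009$. Apply the second part of Theorem \ref{thm:compare} with $\epsilon=0.004(m'-m)$.
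\end{proof}

\newpage
\begin{center}\large SUPPLEMENTARY MATERIAL\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{SM\arabic{section}}

\section{Proofs of Lemmas in Section \ref{sec:det}}

\begin{proof}[Proof of Lemma \ref{lem:rs}]
Use $a$ as the variable, so that $dm/da=\chi$ and $d\chi/da=-a\chi$. This gives $\chi'(m)=-a$, and then $e_\alpha'(m)=-m+a(\sqrt\alpha+\chi)=a(\sqrt\alpha-\psi)$. Put
\begin{align*}
N(a)=a^2\frac{d\psi}{da}=a^3\chi-a\psi=(a^3+a)\chi-m .
\end{align*}
Then $N'(a)=a^2(2-a^2)\chi$, $N(0)=0$ and $N(\infty)=-1$. So $N$ has exactly one positive zero, and it is positive before this zero and negative after. Since $N(2)=20\varphi(2)-(2\Phi(2)-1)>1.07-0.96>0$, the zero exceeds $2$. Beyond it, $N\le0$ gives $\chi\le\psi/a^2\le\psi/4$. Finally, $0<\psi\le1/a\to0$ as $m\to1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Choose $m_0<m_1<m_2$ in $J$ with $h(m_1)>h(m_2)$. Let $I=[m_0,m_2]$ and
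\begin{align*}
\theta(m)=\epsilon m-K\max\{m_1-m,0\}^2 .
\end{align*}
For $K,\epsilon>0$ this function is $C^1$ with $\theta'>0$. Fix $K$ with $h(m_0)-K(m_1-m_0)^2<h(m_1)$. For all small $\epsilon>0$, the value of $h+\theta$ at $m_1$ exceeds its values at both endpoints, so all maximizers are interior. The function $\epsilon\mapsto\max_I(h+\theta)$ is convex, and every maximizer is a subgradient of it. Choosing $\epsilon$ at a point of differentiability makes the maximizer unique. The second statement follows by applying the first to $m\mapsto h(-m)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dyn}]
Every $\sigma$ on the sphere of overlap $m$ satisfies $H(\sigma)\ge H(\sigma^\mu)+\epsilon n$. So $\sigma^\mu$ is not on this sphere, all its neighbors lie in the ball, and it is a local minimum. By reversibility, the chain is at a given $\sigma$ at a given time with probability at most $e^{-\beta(H(\sigma)-H(\sigma^\mu))}$. To leave the ball it must visit the sphere. A union bound over times and points of the sphere bounds this probability by $e^n2^ne^{-\beta\epsilon n}\le(2/e)^n$.
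\end{proof}

\section{Proofs of Lemmas in Section \ref{sec:analysis}}

We begin with a bound that is used twice. Let $m\in[0,1)$ be a possible value of $\bar\sigma$, and let $a=a(m)$. For $\sigma\in\Sigma_m$ we have $\ip g\sigma\le\sum_i|g_i+a|-nam$, and $\E|g_1+a|=am+\chi(m)$. Since $\E\ip g\one=0$,
\begin{align}\label{eq:width}
\gw\{\sigma_\perp:\sigma\in\Sigma_m\}\le n\chi(m),\qquad\norm{\sigma_\perp}^2=n(1-m^2).
\end{align}
This also holds at $m=1$. Note further that $G\one$ is independent of the restriction of $G$ to $\one^\perp$.

\begin{proof}[Proof of Lemma \ref{lem:limit}]
Each $\sigma\in\Sigma_m$ is within Euclidean distance $(2n|[m]-[m']|)^{1/2}$ of a point of $\Sigma_{m'}$. Since $\E\norm G\le\sqrt n+\sqrt q$, we get
\begin{align*}
|L_n(m)-L_n(m')|\le C\big(|m-m'|+2/n\big)^{1/2}.
\end{align*}
Also $L_n(1)=\E\norm{G\one}/n\to\sqrt\alpha$. The first claim follows from the Arzel\`a--Ascoli theorem, applied to the linear interpolation of $L_n$ between grid points. The second follows from (F1) and a union bound over at most $n+1$ overlaps, because $M_m$ is $\sqrt n$-Lipschitz.
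\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lindeberg}]
For $\beta>0$ and a matrix $B$, let $F(B)=\beta^{-1}\log\sum_{(u,\sigma)\in\mathcal T}\exp(\beta u^\top B\sigma)$. It differs from the maximum by at most $\beta^{-1}\log|\mathcal T|\le C\beta^{-1}n\log n$. The third derivative of $F$ in $B_{\nu i}$ is $\beta^2$ times the third central moment of $u_\nu\sigma_i$ under a probability measure on $\mathcal T$. For $\nu\notin S$ it is thus at most $8\beta^2\tau^3$ in absolute value.

Replace the entries outside the rows $S$ one at a time. A uniform sign and a standard normal variable have the same first two moments. By Taylor's formula, each replacement changes $\E F$ by at most $C\beta^2\tau^3$. The total error is at most $C(\beta^{-1}n\log n+\beta^2n^{4/5})$. Take $\beta=n^{1/20}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
Write $m$ for $[m]$. The strict inequality (\ref{eq:adm}) holds for it with a margin that does not depend on $n$. Put $K=\pi/(2m)>1$ and $b=\sqrt{r^2+Ks^2}$. For unit vectors $u$ and $\sigma\in\Sigma_m$, define
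\begin{align*}
X_{u,\sigma}&=rm\,u^\top G\one+r\,u^\top G\sigma_\perp+\sqrt{\pi/2}\;s\ip g{\sigma_\perp},\\
X'_{u,\sigma}&=rm\,u^\top G\one+b\,u^\top G\sigma_\perp .
\end{align*}
The expectation in the lemma equals $\E\max X$. In each process, the summands are independent.

Take two indices $(u,\sigma)$ and $(\tilde u,\tilde\sigma)$, and let $\rho=\ip\sigma{\tilde\sigma}/n\in[2m-1,1]$. Then $\E\ip g{\sigma_\perp-\tilde\sigma_\perp}^2=2n(1-\rho)$, while
\begin{align*}
\E\big(u^\top G\sigma_\perp-\tilde u^\top G\tilde\sigma_\perp\big)^2=2n\Big(1-m^2-\ip u{\tilde u}(\rho-m^2)\Big)\ge2n\big(1-m^2-|\rho-m^2|\big).
\end{align*}
The right side is at least $2nm(1-\rho)$. This is clear for $\rho\ge m^2$. For $\rho<m^2$ it is equivalent to $(1+m)\rho\ge(1+m)(2m-1)$. Since $b^2-r^2=\pi s^2/(2m)$, the increments of $X'$ dominate those of $X$, and (F3) applies.

Let $M=nL_n(m)$ and $M_\perp=\E\max_{\sigma\in\Sigma_m}\norm{G\sigma_\perp}$. We have $X'_{u,\sigma}=r\,u^\top G\sigma+(b-r)u^\top G\sigma_\perp$. We also have $0\le b-r\le K(1-r)$, because
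\begin{align*}
\big(1+(K-1)(1-r)\big)^2-b^2=K(K-1)(1-r)^2\ge0 .
\end{align*}
Therefore $\E\max X\le rM+(1-r)KM_\perp$. By (F4) and (\ref{eq:width}), $M_\perp\le\sqrt{qn(1-m^2)}+n\chi(m)$. A single configuration shows that $M\ge(1+o(1))n\sqrt\alpha$. Hence (\ref{eq:adm}) gives $KM_\perp\le M$ for large $n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cap}]
Let $u_0=G\one/\norm{G\one}$, and condition on $G\one$. Recall that $\norm{G\one}/n\to\sqrt\alpha$ in probability. Write $\chi=\chi(m)$ and $\Lambda=\sqrt\alpha+\chi$.

\emph{A lower bound on $L$.} The projection of $G^\top u_0$ onto $\one^\perp$ has the law of the projection of a standard normal vector. It is independent of the restriction of $(I-u_0u_0^\top)G$ to $\one^\perp$. Choose $\tilde\sigma\in\Sigma_m$ to maximize $u_0^\top G\tilde\sigma_\perp$, by placing its minus signs on the smallest coordinates of that projection. By the law of large numbers,
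\begin{align*}
n^{-1}u_0^\top G\tilde\sigma\to m\sqrt\alpha+\chi,\qquad n^{-2}\norm{(I-u_0u_0^\top)G\tilde\sigma}^2\to\alpha(1-m^2)
\end{align*}
in probability. Hence
\begin{align*}
L(m)^2\ge\alpha+2m\sqrt\alpha\,\chi+\chi^2=\Lambda^2-2(1-m)\sqrt\alpha\,\chi .
\end{align*}
In particular $L(m)\ge\sqrt\alpha+m\chi$. Since also $\Lambda\ge\sqrt\alpha+m\chi$, we obtain
\begin{align}\label{eq:deficit}
\Lambda-L(m)\le\sqrt\alpha\,(1-m)\gamma(m).
\end{align}

\emph{The angle with $u_0$.} For $\vartheta\in[0,\pi]$, let $T_\vartheta$ be the set of unit vectors at angle $\vartheta$ from $u_0$. Then $\gw(T_\vartheta)\le\sqrt q\sin\vartheta$. Let $z\in[0,1]$ be a possible overlap. For $u\in T_\vartheta$ and $\tilde\sigma\in\Sigma_z$, we have $u^\top G\tilde\sigma=z\norm{G\one}\cos\vartheta+u^\top G\tilde\sigma_\perp$. By (F4), (\ref{eq:width}) and (F1), with conditional probability at least $1-2e^{-\epsilon^2n/2}$,
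\begin{align*}
\max_{u\in T_\vartheta,\,\tilde\sigma\in\Sigma_z}u^\top G\tilde\sigma\le z\norm{G\one}\cos\vartheta+\sqrt{qn(1-z^2)}\,\sin\vartheta+n\chi(z)+\epsilon n .
\end{align*}
Take a union bound over $z$ and over a finite $\epsilon$-net of angles. Every unit vector is within distance $\epsilon$ of some $T_\vartheta$ with $\vartheta$ in the net, and $\norm G\le C\sqrt n$ with probability tending to one. So the bound holds for all $z$ and $\vartheta$ at once, with $C\epsilon n$ in place of $\epsilon n$.

Now let $\sigma$ be as in the lemma. Let $\vartheta$ be the angle between $G\sigma$ and $u_0$, and write $m=\cos\vartheta_0$ with $\vartheta_0\in(0,\pi/2)$. Since $\epsilon$ is arbitrary, we get
\begin{align*}
L(m)\le\sqrt\alpha\cos(\vartheta-\vartheta_0)+\chi+o_\p(1).
\end{align*}
With (\ref{eq:deficit}), this gives $1-\cos(\vartheta-\vartheta_0)\le(1-m)\gamma(m)+o_\p(1)$. The triangle inequality for chords of the unit circle then yields
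\begin{align*}
\sqrt{1-\cos\vartheta}\le\sqrt{1-\cos\vartheta_0}+\sqrt{1-\cos(\vartheta-\vartheta_0)}\le\sqrt{1-m}\,\Big(1+\sqrt{\gamma(m)}\Big)+o_\p(1).
\end{align*}
Thus $\cos\vartheta\ge\kappa(m)-o_\p(1)$, as claimed.
\end{proof}

\end{document}
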